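\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pr}{pr}
\newcommand\eps{\varepsilon}
\newcommand\CC{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\HH{\mathfrak{H}}
\newcommand\Fbar{\overline{\F}}
\newcommand\Qbar{\overline{\Q}}
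\newcommand\Xbar{\overline{X}}
\newcommand\Zbar{\overline{Z}}

\begin{document}

\title{Jacobians isogenous to products of two abelian surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shankar and Tsimerman conjecture that every abelian fourfold over $\Fbar_p$ is
isogenous to a Jacobian. We prove a statistical form of this conjecture for
products of two surfaces, with no extension of the base field: as the
characteristic of $\F_q$ goes to infinity, almost every product of two
principally polarized abelian surfaces over $\F_q$ is isogenous over $\F_q$ to
the Jacobian of a curve of genus~$4$. The proof computes the first two moments
of the number of genus~$4$ curves that lie on a given abelian surface and whose
complementary surface is in a given isogeny class.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Honda--Tate theory lists the isogeny classes of $g$-dimensional abelian
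varieties over a finite field $\F_q$, but it does not say which of them contain
the Jacobian of a curve.\footnote{When we speak of the Jacobian of a curve, the
curve is smooth, projective and geometrically irreducible.}
The answer for $g=2$ is given in \cite{HNR}. For $g=3$ an indecomposable
principally polarized abelian variety is still a Jacobian over the algebraic
closure \cite{OU}. For $g=4$ the Jacobians form only a hypersurface in the
moduli space, and one has to decide whether an isogeny class meets it.

Over $\Qbar$ there are fourfolds isogenous to no Jacobian \cite{CO,Tsi}, and in
a precise sense most fourfolds have this property \cite{MZ}; see \cite{ST21}
for global function fields. Over finite fields the opposite is expected.
Shankar and Tsimerman \cite[\S2]{ST18} conjecture, on the basis of the sizes of
isogeny classes, that every abelian fourfold over $\Fbar_p$ is isogenous to a
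Jacobian. They use additive combinatorics to prove an analogue for a particular
hypersurface in a high power of the modular curve. For Jacobians themselves
there are computations over small fields, such as those of \cite[\S5]{DKRV}.

In this paper we ask whether a typical product of two abelian surfaces is
isogenous to a Jacobian, and we show that it is. Let $\rho(q)$ be the
proportion of pairs $(Y,Y')$ of principally polarized abelian surfaces over
$\F_q$ such that $Y\times Y'$ is isogenous over $\F_q$ to the Jacobian of a
curve over $\F_q$. Our main result, Theorem~\ref{T:main}, says that
\begin{equation}\label{eq:main}
\lim_{p\to\infty}\ \inf_{n\ge1}\rho(p^n)=1 .
\end{equation}
Equivalently, for almost all pairs $(C_1,C_2)$ of genus~$2$ curves over a finite
field of large characteristic there is a genus~$4$ curve $C$ over the same
field with
\[
\#C(\F_{q^m})=\#C_1(\F_{q^m})+\#C_2(\F_{q^m})-(q^m+1)\qquad\text{for all }m\ge1.
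\]
This does not prove the conjecture, since it allows exceptions and does not
treat simple fourfolds. On the other hand it requires neither a twist nor an
extension of $\F_q$, which is more than the conjecture predicts (compare
\cite[Ex.~5.21]{DKRV}).

In Section~\ref{sec:glue} we glue two $(1,\ell)$-polarized surfaces along the
kernels of their polarizations. For elliptic curves this is the method of
\cite{FK} and \cite{HLP}. For surfaces the gluing is a Jacobian only along a
hypersurface $Z$ in a product of two Siegel threefolds.
Theorem~\ref{T:geometry} shows that, for large $\ell$, the fibres of $Z$ are
irreducible, have full monodromy, and move in a nondegenerate way. It relies on
the work of Zahariuc \cite{Zah} and of Knutsen, Lelli-Chiesa and Mongardi
\cite{KLM} on Severi varieties, and on the work of Colombo, Frediani and Ghigi
\cite{CFG} on the second fundamental form of the Torelli map. We also use
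equidistribution of closed orbits, which Tayou and Tholozan \cite{TT} have
applied to Hodge loci such as the loci of split Jacobians.

A typical isogeny class of surfaces has about $q^{3/2}$ members, and each member
can be glued to a Jacobian with about $q^2$ of the $q^3$ available partners. So
we expect these partners to cover almost everything, and to prove this we must
count the partners shared by two isogenous surfaces. They lie on a curve, whose
irreducible components are described in Section~\ref{sec:fibres}. The result,
Proposition~\ref{P:product}, is an analogue for sparse relations of a key step
in Tao's algebraic regularity lemma \cite{Tao}. In Section~\ref{sec:averages}
we show that, in most isogeny classes, this curve has on average one component
defined over $\F_q$. There we use the classical device of shifting a sum before
applying the Cauchy--Schwarz inequality, with isogenies as the shifts.

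Finally, in Section~\ref{sec:moments} we compute the two moments and
obtain~\eqref{eq:main} by letting $\ell$ vary.

\section{Gluing two abelian surfaces}\label{sec:glue}

Fix a prime $\ell\ge5$ and a primitive $3\ell$th root of unity $\zeta$. Let
$L=L_1\perp L_2$ be the symplectic lattice with $L_1=\Z e\oplus\Z f$ and
$L_2=\Z e'\oplus\Z f'$, where $\langle e,f\rangle=1$ and
$\langle e',f'\rangle=\ell$. Let $\Gamma_\ell\subset\Sp(L)$ be the subgroup that
acts trivially on $L^\vee/L$, and let $\Gamma$ be the kernel of the surjection
$\Gamma_\ell\to\Sp_4(\F_3)$. We write $\HH_g$ for the Siegel upper half space.

Let $X$ be the fine moduli scheme over $\Z[\zeta,1/3\ell]$ of quadruples
$(A,\lambda,\kappa,\alpha)$, where $\lambda$ is a polarization of type
$(1,\ell)$ on an abelian surface $A$, and $\kappa\colon\F_\ell^2\to\ker\lambda$
and $\alpha\colon\F_3^4\to A[3]$ are symplectic isomorphisms. We have
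$X(\CC)=\Gamma\backslash\HH_2$ and $\pi_1(X(\CC))=\Gamma$.

Put $w=\operatorname{diag}(1,-1)$. Given points $x=(A,\lambda,\kappa,\alpha)$
and $y=(B,\lambda',\kappa',\alpha')$ of $X$, the product polarization descends
to a principal polarization on
\[
A_{x,y}=(A\times B)/\{(\kappa(v),\kappa'(wv)) : v\in\F_\ell^2\}.
\]
Conversely, every principally polarized fourfold with a subsurface of type
$(1,\ell)$ arises in this way from that surface and its complement; see
\cite[\S12.1]{BL} or \cite{Bor}.

\begin{definition}\label{D:Z}
Let $Z'=(X\times X)\times_{\mathcal A_4}\mathcal M_4$. Its points are the pairs
$(x,y)$ together with a genus~$4$ curve $C$ and a polarized isomorphism
$\Jac C\cong A_{x,y}$.

A hypersurface $F(x,y)=0$ in a product of two complex threefolds is
\emph{nondegenerate} at a point if $d_xF$ and $d_yF$ are nonzero there and the
mixed second derivatives of $F$ give a perfect pairing between $\ker d_xF$ and
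$\ker d_yF$.
\end{definition}

By Torelli's theorem $Z'$ is a scheme, and the map
$(\pr_1,\pr_2)\colon Z'\to X\times X$ is quasi-finite. In characteristic $0$
each of its components has dimension at least $6+9-10=5$.

\begin{theorem}\label{T:geometry}
There is an $\ell_0$ such that for every prime $\ell\ge\ell_0$ exactly one
irreducible component $Z$ of $Z'_{\Qbar}$ dominates the second factor. With its
reduced structure it has the following properties.
\begin{enumerate}
\item\label{it:irr} The generic fibres of $\pr_1$ and $\pr_2$ on $Z$ are
geometrically irreducible surfaces.
\item\label{it:mon} For a very general fibre of $\pr_2$, the map $\pr_1$ takes
the fundamental group of its smooth locus onto~$\Gamma$.
\item\label{it:nondeg} The image of $Z$ in $X\times X$ is nondegenerate at its
generic point.
\end{enumerate}
\end{theorem}

We need two lemmas.

\begin{lemma}\label{L:nondeg}
For all large primes $\ell$, the image of $Z'(\CC)$ contains a germ of a
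nondegenerate hypersurface.
\end{lemma}

\begin{proof}
Let $\mathcal J\subset\HH_4$ be the smooth hypersurface of period matrices of
non-hyperelliptic curves. For $g\in\Sp_8(\R)$ let
$j_g\colon\HH_2\times\HH_2\to\HH_4$ be the block diagonal embedding followed by
$g$. Let $\Omega$ be the set of $g$ such that the pullback by $j_g$ of a local
equation of $\mathcal J$ is nondegenerate at one of its zeros. This set is open.
It is invariant on the left under $\Sp_8(\Z)$ and on the right under
$H=\Sp_4(\R)\times\Sp_4(\R)$.

We first show that $\Omega$ is not empty. Take $\tau\in\mathcal J$ corresponding
to a canonical curve $C$ on a smooth quadric $Q$, and put
$V=H^0(C,\omega_C)^\vee$. Then $T_\tau\HH_4=\Sym^2V$ and
$T_\tau\mathcal J=\ker Q$, and this kernel is spanned by the squares $v^2$ of
isotropic vectors. Let $b$ be the second fundamental form of $\mathcal J$ for
the Siegel metric, viewed as a bilinear form on $\ker Q$. By \cite[\S4]{CFG},
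which builds on \cite{CPT}, a curve of genus $n\ge4$ and gonality $k\ge3$ lies
on a quadric for which the second fundamental form has rank greater than
$2n-2k$. So $b$ has rank at least $3$, and there are isotropic vectors
$v_1,v_2,w_1,w_2$ with $\det b(v_i^2,w_j^2)\ne0$.

After a perturbation, $Q$ is nondegenerate on the planes
$V_1=\CC v_1+\CC v_2$ and $V_2=\CC w_1+\CC w_2$. Then $b$ is a perfect pairing
between $\ker Q\cap\Sym^2V_1$ and $\ker Q\cap\Sym^2V_2$. These conditions on
$(V_1,V_2)$ are Zariski open in $\Gr(2,V)^2$. The pairs that are orthogonal for
the Hodge metric are Zariski dense, because they form the fixed locus of the
antiholomorphic involution $(V_1,V_2)\mapsto(V_2^\perp,V_1^\perp)$. We may
therefore take $V_2=V_1^\perp$. The stabilizer of $\tau$ acts on $V$ as the
unitary group, so some $j_g$ passes through $\tau$ with its two factors tangent
to $\Sym^2V_1$ and $\Sym^2V_2$. Since $j_g$ is a totally geodesic embedding of
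a Riemannian product, the mixed derivatives in Definition~\ref{D:Z} are given by
$b$, up to a nonzero scalar. Thus $g\in\Omega$.

The gluing map $(x,y)\mapsto A_{x,y}$ is uniformized by some $j_{g_\ell}$. The
orbit of $g_\ell$ under $H$ in $\Sp_8(\Z)\backslash\Sp_8(\R)$ is closed and has
finite volume, since $g_\ell Hg_\ell^{-1}$ is defined over $\Q$. It determines
the types of the two sublattices, so distinct primes give distinct orbits. The
group $H$ is semisimple without compact factors, has finite centralizer, and is
a maximal connected subgroup. For such a group every sequence of distinct closed
orbits equidistributes; see \cite{MS} and \cite[Thm.~1.3]{EMV}. Hence
$g_\ell\in\Omega$ for all large $\ell$.
\end{proof}

The next lemma is close to a calculation of Hulek and Sankaran \cite[\S5]{HS}.
For $v\in L$ we write $T_v$ for the transvection
$x\mapsto x+\langle v,x\rangle v$. We will use, here and in
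Section~\ref{sec:averages}, that an infinite normal subgroup of an arithmetic
subgroup of $\Sp_4(\Q)$ has finite index \cite[Ch.~IV]{Mar}, and is therefore a
congruence subgroup \cite{BMS}.

\begin{lemma}\label{L:normal}
The smallest normal subgroup $N$ of $\Gamma_\ell$ that contains $T_e$ is
$\Gamma_\ell$.
\end{lemma}

\begin{proof}
Clearly $N\supset\SL(L_1)$. For $v\in L_1$ and $u\in L_2$ define
$E_{v,u}\in\Gamma_\ell$ by
$x\mapsto x+\langle v,x\rangle u+\langle u,x\rangle v$. For $u,u'\in L_2$ we
have
\[
E_{f,-u}(e)=e+u,\qquad T_{e+u}=T_eE_{e,u}T_u,\qquad
E_{e,u}E_{e,u'}=E_{e,u+u'}T_e^{\langle u,u'\rangle}.
\]
So the class $t(u)$ of $T_u$ in $\Gamma_\ell/N$ is inverse to that of $E_{e,u}$,
and $t$ is a homomorphism on $L_2$. From $T_{-u}=T_u$ we get $t(u)^2=1$.
Conjugation by $T_{u'}$ gives $t(u)=t(u+\langle u',u\rangle u')$, so
$t(e')^\ell=t(f')^\ell=1$. Since $\ell$ is odd, $t$ is trivial. Therefore $N$
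contains all the $T_u$, $E_{e,u}$ and $E_{f,u}$. The congruence subgroup
$N\cap\SL(L_2)$ contains every conjugate of
$\left(\begin{smallmatrix}1&\ell\\0&1\end{smallmatrix}\right)$, so by
Wohlfahrt's theorem \cite{Woh} it contains the principal congruence subgroup of
level $\ell$, which is $\Gamma_\ell\cap\SL(L_2)$.

Now let $g\in\Gamma_\ell$ and write $ge=ae+bf+u$ with $u\in L_2$. Using
$\SL(L_1)$ we can make $b=0$. As $\langle ge,L\rangle=\Z$, some $E_{f,u'}$ then
makes $a$ and $b$ coprime, and another element of $\SL(L_1)$ followed by another
$E_{f,u''}$ takes the vector to $e$. So modulo $N$ we may assume $ge=e$. Using
the $E_{e,u}$ and $T_e$ we may also assume $gf=f$. Then
$g\in\Gamma_\ell\cap\SL(L_2)\subset N$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T:geometry}}]
We work over $\CC$. At first we forget the structures $\alpha$ and $\alpha'$,
and we call the resulting orbifold $\mathcal Z'$. Fix a very general
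$(B,\lambda',\kappa')$ and let $\beta$ be the dual polarization on $B^\vee$,
which also has type $(1,\ell)$. A point of the fibre of $\mathcal Z'$ over $B$
gives a map $\phi\colon C\to\Jac C\to B^\vee$, defined up to translation, and
the class of $\phi_*[C]$ is $\beta$; see \cite[\S\S5.4 and 11.6]{BL}. Since
$\beta$ is primitive, $\phi$ is birational onto its image.

Conversely, a map $\phi$ of class $\beta$ from a curve of genus at least $3$ is
surjective on $H_1(-,\Z)$. Indeed, otherwise $\phi$ factors through an isogeny
of degree $n>1$. The lifted curve has self-intersection $2\ell/n$, which forces
$n=\ell$ and arithmetic genus $2$, a contradiction. So for $C$ of genus $4$ the
map $\phi^*$ embeds $(B,\lambda')$ in $\Jac C$, with complement
$A=\ker\phi_*$, and $\kappa'$ determines $\kappa$. The fibre is thus the space
of genus~$4$ maps of class $\beta$, modulo translation.

Every component of the space of such maps has dimension at least $4$. By a lemma
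of Arbarello and Cornalba \cite[Ch.~XXI, \S9]{ACG} its dimension is at most
$h^0(\omega_C(-R))$, where $R$ is the ramification divisor of a general member.
So the dimension is $4$ and $R=0$. Zahariuc \cite[Thm.~1.1]{Zah} proves that, on
a general $(1,d)$-polarized surface, the irreducible components of the space of
unramified maps of given genus at least $3$ in the primitive class are
distinguished by the largest isogeny through which the maps factor. Here that
isogeny is always trivial, so our fibre is an irreducible surface.

It follows that exactly one component of $\mathcal Z'$ dominates the second
factor. By symmetry the same holds for the first factor, and by
Lemma~\ref{L:nondeg} these two components coincide when $\ell$ is large. Choose
a smooth dense open part of this component on which $\pr_2$ is a topological
fibration. Its fundamental group maps onto $\Gamma_\ell$ under $\pr_1$, because
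the general fibre of $\pr_1$ is irreducible. So the monodromy group $M$ of
$H_1(A,\Z)\cong L$ along a fibre of $\pr_2$ is normal in $\Gamma_\ell$.

By \cite[Thm.~1.1]{KLM}, the Severi variety of integral curves of class $\beta$
with $\delta$ nodes is nonempty and smooth of the expected codimension $\delta$
for $0\le\delta\le\ell-1$. So there is a nodal curve of geometric genus $3$, and
its nodes can be smoothed independently. Smoothing one node, we find that $M$
contains $T_\gamma$, where $\gamma\in H_1(C,\Z)$ is a nonseparating vanishing
cycle. We have $\phi_*\gamma=0$, so $\gamma\in L$. The homology of the genus~$3$
curve is $\gamma^\perp/\gamma$, and it surjects onto $H_1(B^\vee,\Z)$. Hence
$H_1(C,\Z)=\gamma^\perp+L$ and $\langle\gamma,L\rangle=\Z$. We can therefore
take $\gamma$ as the basis vector $e$, and Lemma~\ref{L:normal} gives
$M=\Gamma_\ell$.

Since $M$ surjects onto $\Sp_4(\F_3)$, the fibre remains irreducible when we
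restore the level~$3$ structures, and its monodromy group becomes $\Gamma$. This
proves the uniqueness of $Z$ and \eqref{it:mon}. Symmetry and
Lemma~\ref{L:nondeg} then give \eqref{it:irr} and \eqref{it:nondeg}.
\end{proof}

\section{Intersections of two fibres}\label{sec:fibres}

From now on $\ell\ge\ell_0$. We call a subset of $X$ or of $X\times X$
\emph{invariant} if it is the preimage of a $\Q$-subscheme of the coarse moduli
space of $(1,\ell)$-polarized surfaces, or of its square. Every proper closed
subset lies in an invariant proper closed subset. We replace $Z$ by its smooth
locus, and then by the preimage of an invariant dense open set over which
$\pr_2$ is smooth with geometrically irreducible fibres. Write
\[
Z_x=\pr_1^{-1}(x),\qquad Z^y=\pr_2^{-1}(y),\qquad
S_x=\overline{\pr_2(Z_x)},\qquad S^y=\overline{\pr_1(Z^y)}.
\]

In this section all points have coordinates in $\CC$. We write $d(a/b)$ for the
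transcendence degree of $\Qbar(a,b)$ over $\Qbar(b)$, and $d(a)$ when $b$ is
absent. A subvariety is \emph{constant} if it is defined over $\Qbar$.
Nondegeneracy says that $(x,y)\mapsto(x,T_xS^y)$ and $(x,y)\mapsto(y,T_yS_x)$
are generically finite on the image of $Z$. This has two consequences, each of
which also holds with $x$ and $y$ exchanged.
\begin{itemize}
\item[(N1)] If $(x,y)$ is generic on the image of $Z$, then $y$ is algebraic
over the field of definition of $(x,T_xS^y)$.
\item[(N2)] If $d(x)=3$ and $S_x$ is defined over a countable algebraically
closed field $K$, then $x\in X(K)$.
\end{itemize}
To see (N2), take $y$ generic on $S_x$ over $K(x)$. Then $x$ is algebraic over
$K(y)$ and independent of $y$ over $K$.

Let $W=\{(z,z')\in Z\times Z:\pr_2(z)=\pr_2(z')\}$. This is a smooth irreducible
variety of dimension $7$, and it maps to $X\times X$ by $\pr_1\times\pr_1$. If
its generic point lies over $(x,x')$ and $y$, then $d(x'/x,y)=2$, so
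$S_x\ne S_{x'}$ by (N2). Hence $d(y/x,x')\le1$, and $W$ dominates $X\times X$.
Let $\Pi$ be the normalization of $X\times X$ in the function field of $W$. Its
general fibre is the set of irreducible components of the curve $W_{x,x'}$.

\begin{proposition}\label{P:product}
There are a dense open set $U\subset X$ and a connected finite \'etale cover
$P\to U$ such that $\Pi$ is \'etale over $U\times U$ and its restriction to
$U\times\{x'\}$ is isomorphic to $P$ for every geometric point $x'$ of $U$.
Every nontrivial subcover of the Galois closure of $P$ is ramified along some
divisor of $X$.
\end{proposition}

\begin{proof}
Choose a projective model $\Xbar'$ of the second factor. By resolving the
rational map $x\mapsto S_x$ to the Hilbert scheme of $\Xbar'$, we find a smooth
projective model $\Xbar$ of the first factor over which the closure of the image
of $Z$ in $\Xbar\times\Xbar'$ has fibres of dimension at most $2$. Let $\Zbar$
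be the normalization of this closure in the function field of $Z$. It is finite
over $\Xbar\times\Xbar'$.

Fix a generic point $z'$ of $Z$, lying over $(x',y)$, and let $K$ be the
algebraic closure of $\Qbar(x')$. Let $P\to\Xbar_K$ be the finite normal cover
obtained by restricting $\Pi$ to $X\times\{x'\}$. It is irreducible, because the
corresponding part of $W$ is smooth over the irreducible surface $Z_{x'}$ with
irreducible fibres. Write its branch divisor as $D=D_0+D_1$, where $D_0$ is the
sum of the constant components. The map $z\mapsto(z,z')$ shows that the pullback
of $P$ to $\Zbar^y$ has a rational section. We will deform this section to a
fibre that is independent of $x'$.

\smallskip
\emph{Step 1. On $\Zbar^y$, the divisor $\pr_1^*D_1$ is reduced and has no
component in common with $\pr_1^*D_0$.}
The generic point of $\Zbar^y$ does not map into $D$, because $W$ dominates
$X\times X$. Let $z$ be a generic point over $K(y)$ of a component of
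$\pr_1^*D_1$ on $\Zbar^y$, and put $x=\pr_1(z)$. Then $d(x,y,x')=6$, and $x$ lies
on a nonconstant component $D'$ of $D$.

Suppose that $d(x,y)=4$. Then $d(x)\ge2$ by the choice of $\Xbar$. If $x$ and
$x'$ were independent, $D'$ would contain the constant variety with generic
point $x$, which is impossible. So $d(x'/x)\le2=d(x'/x,y)$. This means that the
surface $S^y$, on which $x'$ is generic over $\Qbar(x,y)$, is defined over the
algebraic closure of $\Qbar(x)$. By (N2) we get $d(x,y)\le3$, a contradiction.
Therefore $d(x,y)=5$. So $z$ is generic on $Z$, and in particular $x\notin D_0$.

Suppose that $d(x,x')\le4$. Then $d(y/x,x')=2$, so $S_x=S_{x'}$. By (N2) the
point $x$ is defined over $K$, and $d(x,y,x')=5$, again a contradiction. So
$d(x,x')=5$, the point $x$ is generic on $D'$ over $K$, and $d(y/x,x')=1$. The
plane $T_xD'$ is defined over $K(x)$, so by (N1) it differs from $T_xS^y$. Since
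$\pr_1$ restricted to $Z^y$ is an immersion at $z$, the divisor $\pr_1^*D_1$ is
reduced at $z$.

\smallskip
\emph{Step 2. If $\eta$ is generic over $K$, then $P$ splits completely over
$Z^\eta$.}
Let $\Lambda$ be a hyperplane section of $\Zbar$, generic over $K(y)$. The point
$y$ is generic over the field of definition of $\Lambda$ and $D_0$. So, over a
neighbourhood of $y$, the map $\Lambda\to\Xbar'$ is a smooth projective family
of curves and the reduced preimage of $D_0$ is finite \'etale. By Step~1 the
same is true for the reduced preimage of $D$. The complement of this preimage is
therefore a topologically locally trivial family of curves near $y$, over which
$P$ is \'etale. As $P$ has a section over the fibre at $y$, it has one over the
fibre at a nearby generic point $\eta$. By Bertini's irreducibility theorem, $P$
has a rational section over $Z^\eta$.

By Theorem~\ref{T:geometry}\eqref{it:irr}, the absolute Galois group of $K(Z)$
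surjects onto that of $K(X)$ via $\pr_1$, so it acts transitively on the generic
fibre of $P$. The absolute Galois group of the geometric generic fibre of
$\pr_2$ is a normal subgroup, and we have just seen that it has a fixed point.
So it acts trivially.

\smallskip
\emph{Step 3. We have $D_1=0$.}
Otherwise, let $x$ be generic over $K$ on a nonconstant component $D'$. Then
$d(x)=3$. Take a point $z$ of $Z_x$ that is generic over $K(x)$, lying over
$(x,\eta)$. By (N2) the surface $S_x$ is not defined over $K$, so $\eta$ is
generic over $K$. By (N1) the planes $T_xS^\eta$ and $T_xD'$ are different. The
pullback of $P$ to $Z^\eta$ is then ramified at $z$, contrary to Step~2.

\smallskip
So each component of the branch divisor of $\Pi$ is pulled back from one of the
factors, and by purity $\Pi$ is \'etale over some $U\times U$. The first
assertion follows from $\pi_1(U\times U)=\pi_1(U)\times\pi_1(U)$. A subcover of
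the Galois closure of $P$ that is ramified along no divisor of $X$ is \'etale
over $X$. It splits over $Z^\eta$, so it is trivial by
Theorem~\ref{T:geometry}\eqref{it:mon}.
\end{proof}

We shrink $U$ so that it is invariant and, for a suitable invariant proper
closed set $\Delta\subset X\times X$, the following hold.
\begin{itemize}
\item[(U1)] For $x\in U$, the fibre $Z_x$ is a geometrically irreducible
surface.
\item[(U2)] For $x\in U$, we have $\dim W_{x,x'}\le1$ for all but a bounded
number of $x'\in U$.
\item[(U3)] Over $(U\times U)\setminus\Delta$, the fibres of $W\to\Pi$ are
geometrically irreducible curves.
\item[(U4)] No component of $\Delta$ has the form $X\times V$.
\end{itemize}
Property (U2) follows from (N2). To obtain (U4) we remove the offending $V$ from
$U$ and replace $\Delta$ by the closure of $\Delta\cap(U\times U)$. We write
$\Delta_x=\{x':(x,x')\in\Delta\}$.

\section{Averages over isogeny classes}\label{sec:averages}

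Pairs of isogenous surfaces are too sparse in $X\times X$ for the Lang--Weil
estimate to apply to them directly. We will instead move points within their
isogeny classes.

For distinct primes $r,s\equiv1\bmod3\ell$, let $X(rs)\to X$ be the cover
obtained by adding symplectic bases of $A[r]$ and $A[s]$. We order each basis so
that its first two vectors span an isotropic subgroup. Dividing $A$ by this
subgroup of $A[r]$ gives a finite \'etale map $t_r\colon X(rs)\to X$. The
structures $\kappa$ and $\alpha$ pass to the quotient because
$r\equiv1\bmod3\ell$. We define $t_s$ in the same way.

\begin{lemma}\label{L:hecke}
If $r$ and $s$ are large enough, the following hold over $\Qbar$.
\begin{enumerate}
\item\label{it:indep} The fibre product of $t_r^*P$ and $t_s^*P$ over $X(rs)$ is
irreducible.
\item\label{it:curve} For $x$ in a dense open subset of $X$, we have
$\dim\bigl(t_r^{-1}\Delta_x\cap t_s^{-1}\Delta_x\bigr)\le1$.
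\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\CC$. We claim that
\begin{equation}\label{eq:distinct}
t_r^{-1}V\ne t_s^{-1}V'\quad\text{for all nonempty proper closed subsets }
V,V'\subset X.
\end{equation}
Suppose that the two sets are equal. The first is stable under $\Sp_4(\F_s)$ and
the second under $\Sp_4(\F_r)$, so their common preimage in $\HH_2$ is stable
under $\Gamma$. It is also stable under $g^{-1}\Gamma g$, where $g$ is the
similitude inducing $t_r$. We may take $g$ to fix $e,e'$ and to multiply $f,f'$
by $r$. The element $T_e^3g^{-1}T_f^3g$ has trace $4-9/r$, so none of its
positive powers lies in $\Gamma$. The stabilizer of the preimage thus contains
the lattice $\Gamma$ with infinite index, and cannot be discrete. Its Lie
algebra is nonzero and normalized by $\Gamma$, so the stabilizer is all of
$\Sp_4(\R)$. This is absurd, and \eqref{eq:distinct} follows.

The cover $t_r$ is dominated by the cover of $X$ with group $\Sp_4(\Z/r^2s)$.
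This group is generated by elements whose orders are powers of $r$ or of $s$, so
it has no proper subgroup of index less than $\min(r,s)$. The same applies to
$t_s$. Hence, for large $r$ and $s$, the Galois closure of $P$ stays connected
under both pullbacks. If \eqref{it:indep} failed, the two pullbacks would have a
nontrivial common subcover $t_r^*P_1\cong t_s^*P_2$. By
Proposition~\ref{P:product}, the branch divisors of $P_1$ and $P_2$ in $X$ would
contradict \eqref{eq:distinct}.

For \eqref{it:curve} it is enough to take $x$ generic. Let $V$ be a
two-dimensional component of $\Delta_x$. By (U4) it is the general member of a
family of surfaces that dominates $X$. So the image of the fundamental group of
its smooth locus is normal in a subgroup of finite index of $\Gamma$. This image
is nontrivial, since a bounded holomorphic function on a smooth quasi-projective
variety is constant. As $\Gamma$ is torsion-free, the image is infinite, and so
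it has finite index. For large $r$ and $s$ the surfaces $t_r^{-1}V$ and
$t_s^{-1}V$ are therefore irreducible, for each such $V$. Now \eqref{it:curve}
follows from \eqref{eq:distinct}.
\end{proof}

Fix a set $\mathcal R$ of $m$ primes congruent to $1$ modulo $3\ell$, all large
enough for Lemma~\ref{L:hecke} and for \eqref{eq:split} below. Let
$U_{\mathcal R}\subset U$ be an invariant dense open set on which
Lemma~\ref{L:hecke}\eqref{it:curve} holds for all distinct
$r,s\in\mathcal R$. We have now made finitely many constructions over $\Qbar$.
They spread out, together with the properties stated above, to all sufficiently
large characteristics. We assume that the characteristic of $\F_q$ is large in
terms of $\ell$ and $\mathcal R$.

Let $\sigma=(\sigma_\ell,\sigma_3)\in\GL_2(\F_\ell)\times\GSp_4(\F_3)$ have
multiplier $q$. Let $X_\sigma$ be the $\F_q$-form of $X_{\Fbar_q}$ whose
rational points are the pairs $(A,\lambda)$ over $\F_q$ with geometric bases
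$\kappa,\alpha$ in which Frobenius acts by $\sigma$. We call $\sigma$ and
$\sigma'$ \emph{compatible} if $\sigma'_\ell=w\sigma_\ell w$. In that case the
gluing map on $X_\sigma\times X_{\sigma'}$ is defined over $\F_q$. Invariant
subsets descend to these forms. So does $Z$, by its uniqueness, and hence so do
$W$ and $\Pi$. We keep the same names for the descended objects. A point of
$Z(\F_q)$ over $(x,y)$ gives a curve $C$ over $\F_q$ with
$\Jac C\cong A_{x,y}$ over $\F_q$.

The constants in the Lang--Weil estimate depend only on geometric Betti numbers,
so they are uniform over all these forms. Below, the constants in $O(\cdot)$
depend only on $\ell$, and those in $O_{\mathcal R}(\cdot)$ may also depend on
$\mathcal R$.

The cover $P$ of $U\subset X_\sigma$ has $O(1)$ forms $P'$ over $\F_q$. For each
of them define a bounded function on $X_\sigma(\F_q)$ by
\[
h_{P'}(x)=\#P'_x(\F_q)-1\quad\text{for }x\in U(\F_q),\qquad
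h_{P'}(x)=0\quad\text{otherwise}.
\]
By a \emph{class} we mean the set of all points of $X_\sigma(\F_q)$ with a given
Weil polynomial. By Tate's theorem the surfaces in a class are isogenous over
$\F_q$, and by the Weil bounds there are $O(q^{3/2})$ classes.

\begin{proposition}\label{P:typical}
All but $O(m^{-1/2}q^3)$ points of $X_\sigma(\F_q)$ lie in a class $I$ with the
following properties, where $I^\circ=I\cap U_{\mathcal R}$:
\begin{enumerate}
\item\label{it:size} $\#I\ge q^{5/4}$ and $\#(I\setminus I^\circ)\le\#I/m$;
\item\label{it:avoid} $\#(I\cap\Delta_x)=O(m^{-1/2}\#I)$ for every
$x\in I^\circ$;
\item\label{it:cancel} $\bigl|\sum_{x\in I}h_{P'}(x)\bigr|\le m^{-1/4}\#I$ for
every $P'$.
\end{enumerate}
\end{proposition}

\begin{proof}
The classes that fail \eqref{it:size} contain $O_{\mathcal R}(q^{11/4})$ points
in all.

Call a point, or its class, \emph{split} at a prime $r$ if its Weil polynomial
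has four distinct roots in $\F_r$. There are $r^2+O(r)$ diagonal matrices in
$\GSp_4(\F_r)$ with multiplier $q$ and distinct entries. The
$\Sp_4(\F_r)$-conjugacy class of each contains eight of them and has
$\#\Sp_4(\F_r)/(r-1)^2$ elements. So, among the matrices with multiplier $q$,
the split ones have proportion
\begin{equation}\label{eq:split}
1/8+O(1/r)\ge1/10
\end{equation}
for large $r$. By the Chebotarev theorem for the covers $X(rs)$, the conditions
at different primes are pairwise independent up to $O_{\mathcal R}(q^{-1/2})$.
Let $k(I)$ be the number of primes in $\mathcal R$ at which $I$ is split.
Chebyshev's inequality shows that the classes with $k(I)<m/20$ contain
$O(q^3/m)$ points, and we discard them.

For each split polynomial modulo $r$, fix a diagonal matrix in $\GSp_4(\F_r)$
with multiplier $q$ and with this characteristic polynomial. If $x$ is split at
$r$, choose a symplectic basis of $A[r]$ in which Frobenius is the fixed matrix,
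and let $\tau_r(x)$ be the quotient by the first two basis vectors. This does
not depend on the basis. The map $\tau_r$ permutes the class of $x$, its inverse
being the quotient by the other two eigenlines. So for every real function $h$
the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:shift}
\frac{k(I)^2}{\#I}\Bigl(\sum_{x\in I}h(x)\Bigr)^2
=\frac1{\#I}\Bigl(\sum_{x\in I}\sum_r h(\tau_rx)\Bigr)^2
\le\sum_{r,s}\sum_{x\in I}h(\tau_rx)\,h(\tau_sx),
\end{equation}
where $r$ and $s$ run over the primes in $\mathcal R$ at which $I$ is split.

First let $h$ be the characteristic function of $\Delta_{x_0}$, with
$x_0\in I^\circ$. The terms with $r=s$ contribute at most $k(I)\#I$. For
$r\ne s$, Lemma~\ref{L:hecke}\eqref{it:curve} shows that the points that
contribute lie on a curve of bounded degree, so there are $O_{\mathcal R}(q)$ of
them. Therefore
\[
\#(I\cap\Delta_{x_0})^2\le(\#I)^2/k(I)+O_{\mathcal R}(q\,\#I),
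\]
and together with \eqref{it:size} this gives \eqref{it:avoid}.

Now let $h=h_{P'}$ and sum \eqref{eq:shift} over all classes. The terms with
$r=s$ contribute $O(mq^3)$. Fix $r\ne s$ and split polynomials modulo $r$ and
$s$, and let $\widetilde X$ be the form of $X(rs)$ given by $\sigma$ and the two
fixed matrices. Its rational points cover the points $x$ with these polynomials
exactly $(r-1)^2(s-1)^2$ times. The maps $t_r$ and $t_s$ on $\widetilde X$ are
defined over $\F_q$ and induce $\tau_r$ and $\tau_s$. Restricting everything to
the open set $\widetilde U=t_r^{-1}U\cap t_s^{-1}U$, we have
\[
\sum_{\xi\in\widetilde X(\F_q)}h(t_r\xi)\,h(t_s\xi)
=\#(t_r^*P'\times_{\widetilde U}t_s^*P')(\F_q)-\#t_r^*P'(\F_q)-\#t_s^*P'(\F_q)
+\#\widetilde U(\F_q).
\]
By Lemma~\ref{L:hecke}\eqref{it:indep} these four threefolds are geometrically
irreducible, so the sum is $O_{\mathcal R}(q^{5/2})$. We conclude that
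\[
\sum_I\frac{k(I)^2}{\#I}\Bigl(\sum_{x\in I}h(x)\Bigr)^2=O(mq^3).
\]
It follows that the classes with $k(I)\ge m/20$ that fail \eqref{it:cancel}
contain $O(m^{-1/2}q^3)$ points.
\end{proof}

\section{The two moments and the main theorem}\label{sec:moments}

We first treat a single prime $\ell$. Here only one of the two surfaces has to
be moved in its isogeny class.

\begin{theorem}\label{T:fixed}
Fix a prime $\ell\ge\ell_0$ and $\eps>0$. Suppose that the characteristic of
$\F_q$ is large enough and that $\sigma$ and $\sigma'$ are compatible. Then for
all but $\eps q^6$ pairs $(x,y)\in X_\sigma(\F_q)\times X_{\sigma'}(\F_q)$ there
is an $x'$ in the class of $x$ such that $A_{x',y}$ is isomorphic over $\F_q$ to
the Jacobian of a genus~$4$ curve over $\F_q$.
\end{theorem}

\begin{proof}
Let $I$ be a class as in Proposition~\ref{P:typical}. For
$y\in X_{\sigma'}(\F_q)$ let $N(y)$ be the number of points of $Z(\F_q)$ over
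$I^\circ\times\{y\}$. By (U1) the first moment is
\[
\sum_yN(y)=\#I^\circ\bigl(q^2+O(q^{3/2})\bigr)=\bigl(1+O(1/m)\bigr)\,q^2\,\#I .
\]
The second moment is
\[
\sum_yN(y)^2=\sum_{x,x'\in I^\circ}\#W_{x,x'}(\F_q).
\]
By (U2), the pairs with $\dim W_{x,x'}=2$ contribute $O(q^2\#I)$, which is
$O(q^{3/4}(\#I)^2)$ since $\#I\ge q^{5/4}$. By
Proposition~\ref{P:typical}\eqref{it:avoid}, the other pairs in $\Delta$
contribute $O(m^{-1/2}q(\#I)^2)$. For the remaining pairs, (U3) gives
\[
\#W_{x,x'}(\F_q)=q\,\#\Pi_{x,x'}(\F_q)+O(q^{1/2}).
\]
For fixed $x'$, Proposition~\ref{P:product} shows that
$\#\Pi_{x,x'}(\F_q)=1+h_{P'}(x)$ for some form $P'$ of $P$. By
Proposition~\ref{P:typical}\eqref{it:size} and \eqref{it:cancel}, the sum of
these nonnegative numbers over $x\in I^\circ$ is at most
$(1+O(m^{-1/4}))\#I$. Altogether,
\[
\sum_yN(y)^2\le\bigl(1+O(m^{-1/4})\bigr)\,q\,(\#I)^2 .
\]
The Cauchy--Schwarz inequality now yields
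\[
\#\{y:N(y)>0\}\ge\frac{\bigl(\sum_yN(y)\bigr)^2}{\sum_yN(y)^2}
\ge\bigl(1-O(m^{-1/4})\bigr)q^3 .
\]
Since $X_\sigma$ and $X_{\sigma'}$ have $q^3+O(q^{5/2})$ rational points, the
number of exceptional pairs $(x,y)$ is $O(m^{-1/4}q^6)$. The implied constant
depends only on $\ell$, so it suffices to choose $m$ large.
\end{proof}

\begin{theorem}\label{T:main}
For every $\eps>0$ there is a $p_0$ such that the following holds for every
finite field $\F_q$ of characteristic at least $p_0$. For all but a proportion
$\eps$ of the pairs $(Y,Y')$ of $\F_q$-isomorphism classes of principally
polarized abelian surfaces over $\F_q$, the product $Y\times Y'$ is isogenous
over $\F_q$ to the Jacobian of a genus~$4$ curve over $\F_q$.
\end{theorem}

\begin{proof}
There are $2q^3+O(q^{5/2})$ isomorphism classes, and all but $O(q^2)$ of them
have automorphism group $\{\pm1\}$. Call $(Y,Y')$ \emph{linked at $\ell$} if
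both surfaces are split at $\ell$ and their Weil polynomials have a common root
modulo $\ell$.

Among the matrices in $\GSp_4(\F_\ell)$ with multiplier $q$, let $\nu_a$ be the
proportion that are split and have $a$ as an eigenvalue. For large $\ell$ we
have $\sum_a\nu_a\ge4/10$ by \eqref{eq:split}. Two matrices share at most four
eigenvalues, so the proportion of linked pairs of matrices is at least
\[
\frac14\sum_a\nu_a^2\ge\frac1{4\ell}\Bigl(\sum_a\nu_a\Bigr)^2\ge\frac1{25\ell}.
\]
Since $\sum1/\ell$ diverges, we can fix a finite set $\mathcal L$ of large
primes $\ell\ge\ell_0$ with
$\prod_{\ell\in\mathcal L}(1-1/(25\ell))<\eps/4$. The moduli spaces of
principally polarized surfaces with full symplectic level structure are
geometrically irreducible. So by the Chebotarev theorem, in large characteristic
all but a proportion $\eps/2$ of the pairs $(Y,Y')$ are linked at some
$\ell\in\mathcal L$.

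Suppose that $(Y,Y')$ is linked at $\ell$ with common root $a$, and let
$G\subset Y[\ell]$ be the corresponding eigenline. The dual of $Y\to Y/G$ is an
isogeny $A\to Y$ of degree $\ell$, and the principal polarization pulls back to
a polarization $\lambda$ of type $(1,\ell)$. The group $\ker\lambda$ contains
the Cartier dual of $G$, so Frobenius acts on it with eigenvalues $q/a$ and $a$,
which are distinct. Hence $(A,\lambda)$ underlies a point $x\in X_\sigma(\F_q)$
with $\sigma_\ell=\operatorname{diag}(a,q/a)$. In the same way $Y'$ gives a
point $y\in X_{\sigma'}(\F_q)$ with $\sigma'_\ell=\sigma_\ell$. This matrix
commutes with $w$, so $\sigma$ and $\sigma'$ are compatible. Unless $(x,y)$ is
one of the exceptions in Theorem~\ref{T:fixed}, the product $Y\times Y'$ is
isogenous over $\F_q$ to a Jacobian $A_{x',y}$.

A given $(x,y)$ comes from at most $(\ell+1)^2$ pairs $(Y,Y')$, and the number
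of triples $(\ell,\sigma,\sigma')$ is bounded in terms of $\mathcal L$. Applying
Theorem~\ref{T:fixed} to each $\ell\in\mathcal L$ with a sufficiently small
constant in place of $\eps$, we lose a further proportion of at most $\eps/2$.
\end{proof}

\begin{remark}
We have not made $p_0$ explicit. It depends on the primes excluded when we
spread out from characteristic $0$. For the same reason, when $p$ is fixed we
can use only finitely many primes $\ell$, and we do not prove that $\rho(p^n)$
tends to $1$ with $n$.
\end{remark}

\end{document}
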